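\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\se}{\mathsf e}
\newcommand{\sg}{\mathsf g}
\newcommand{\sj}{\mathsf j}
\newcommand{\GS}{\mathrm{GS}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{Exact asymptotics of simple random tensors:\\ a Bai--Yin law in every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the leading term of the operator norm of a centered sum of i.i.d.\ simple random tensors of order $p\ge3$. It is the largest norm obtained by adding a few of the summands to a Gaussian tensor with the covariance of the sum. The approximation is dimension-free and holds for sub-Gaussian factors with arbitrary covariances and arbitrary dependence. For symmetric Gaussian tensors, and for independent Gaussian factors, one summand is enough. We deduce a Bai--Yin law for sample moment tensors in $\R^d$. The limit is expressed through ground states of spherical spin glasses and has a first-order phase transition at an explicit multiple of $d^{p-1}$ samples. We also find the exact form of the logarithmic effect for asymmetric tensors.
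\end{abstract}

\section{Introduction}\label{sec:intro}

This paper computes the leading term, constant included, of the operator norm of a centered sum of simple (rank-one) random tensors. Fix $p\ge3$ and let $T_1,\dots,T_N$ be independent copies of $T=X^{(1)}\otimes\cdots\otimes X^{(p)}$, whose factors are centered sub-Gaussian vectors in Hilbert spaces. Put $S=\sum_{i}(T_i-\E T)$, and let $W$ be a centered Gaussian tensor with the covariance of $S$, independent of the sample. Theorem~\ref{thm:main} approximates $\|S\|$ by the largest norm of $W$ plus a bounded number of the $T_i$. When the factors are Gaussian and any two are either identical or independent, it gives
\[
\E\Big\|\sum_{i=1}^N(T_i-\E T)\Big\|=(1+o(1))\;\E\max_{1\le i\le N}\|W+T_i\|\qquad\text{as }N\to\infty,
\]
uniformly over all Hilbert spaces and all covariance operators. From this we obtain a Bai--Yin law for tensors, Theorem~\ref{thm:BY}: if $X_i\sim\mathcal N(0,I_d)$ and $d^{p-1}/N\to\lambda^2$, then
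\[
\sqrt{\frac Nd}\,\Big\|\frac1N\sum_{i=1}^NX_i^{\otimes p}-\E X^{\otimes p}\Big\|\longrightarrow\max_{0\le s\le1}\big\{\lambda s^{p/2}+\GS(s)\big\},
\]
where $\GS(s)$ is the ground state energy of an explicit spherical spin glass. The proofs rest on Theorem~\ref{thm:process}, which approximates a multi-product empirical process by a Gaussian process plus a sparse sum.

\subsection{Main contributions and outline}

The order of magnitude of $\|S\|$ was determined by Al-Ghattas, Chen and Sanz-Alonso \cite{ACS} for symmetric tensors and by Chen and Sanz-Alonso \cite{CS} for asymmetric ones. Their bounds are sums of two terms with unspecified constants. For matrices much more is known, starting with the Bai--Yin law $\|\widehat\Sigma-I_d\|\approx2\sqrt{d/N}+d/N$ \cite{BY}. As far as we know, no such formula was available for any $p\ge3$, even for standard Gaussian data.

We show that the two terms in \cite{ACS,CS} measure two distinct objects, the Gaussian tensor $W$ and a single observation $T_i$, and we determine how these combine. The outcome differs from the matrix case. The term $d/N$ in the Bai--Yin law is visible at every aspect ratio. For $p\ge3$ the corresponding term $d^{p/2}/N$ has no effect on the limit until $d^{p-1}/N$ crosses a positive critical value. This value is the exact threshold for Gaussian approximation of the norm. The logarithmic factor discovered in \cite{CS} switches on at a sharp threshold as well, and Theorem~\ref{thm:log} gives a closed formula on both sides of it.

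The proof has three steps. First, independent Gaussian projections of the factors preserve all the relevant norms up to a small error. The target dimension need only exceed $\log N$ and the \emph{second} largest effective rank by a large factor. Second, after discretization, we compare a truncated process with a Gaussian one in the presence of an arbitrary drift. The observations that exceed the truncation level are placed in the drift, and their number may grow with the effective ranks. Third, we show that a bounded number of these observations achieves the same norm.

The results are stated and compared with the literature in Section~\ref{sec:main}. Section~\ref{sec:tensors} treats tensors and Section~\ref{sec:process} treats empirical processes. Appendix~\ref{app} contains two auxiliary proofs.

\subsection{Notation}

The letter $C$, and the constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $p$ and on the sub-Gaussian constant $\kappa$ below. We write $|x|$ for a Hilbert norm. Tensors are identified with multilinear forms, and $\|A\|=\sup_{|v_1|=\dots=|v_p|=1}|A(v_1,\dots,v_p)|$. Throughout, $N\ge3$ and $I,J\subset\{1,\dots,N\}$. Set
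\[
h(m):=m\log(e+N/m),\qquad h(0):=0 .
\]
The function $h$ is increasing, $h(m)\ge m$, and at most $e^{2h(m)}$ sets $I$ have $|I|\le m$. An $\epsilon$-net of the unit sphere or ball of $\R^n$ is always chosen with at most $(3/\epsilon)^n$ points.

\section{Main results}\label{sec:main}

Subsection~\ref{sub:general} gives the general approximation, Subsection~\ref{sub:limits} evaluates it in two models, and Subsection~\ref{sub:process} gives the underlying result on empirical processes.

\subsection{The norm of a sum of simple random tensors}\label{sub:general}

Let $X=(X^{(1)},\dots,X^{(p)})$, where $X^{(k)}$ is a centered random vector in a separable real Hilbert space $H^{(k)}$, has nonzero trace-class covariance $\Sigma^{(k)}$, and satisfies
\begin{equation}\label{eq:subg}
\|\langle X^{(k)},v\rangle\|_{\psi_2}\le\kappa\|\langle X^{(k)},v\rangle\|_{L_2},\qquad v\in H^{(k)}.
\end{equation}
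The joint law of the factors is otherwise arbitrary. Let $X_1,\dots,X_N$ be independent copies of $X$, and define $T_i$, $S$ and $W$ as in Section~\ref{sec:intro}. The Gaussian tensor $W$ exists because $T$ is square integrable in the Hilbert tensor product. Order the factors so that the effective ranks $r_k:=\Tr(\Sigma^{(k)})/\|\Sigma^{(k)}\|$ satisfy $r_1\ge\dots\ge r_p$, and put
\[
\sigma:=\prod_{k=1}^p\|\Sigma^{(k)}\|^{1/2},\qquad \sg:=\sigma\sqrt{Nr_1},\qquad \sj:=\sigma\prod_{k=1}^p(r_k+\log N)^{1/2},\qquad \se:=\sg+\sj .
\]
In this notation, \cite[Theorem 2.1]{CS} states that
\begin{equation}\label{eq:CS}
\E\|S\|\lesssim\se .
\end{equation}
We compare $\|S\|$ with
\[
V_K:=\max_{|I|\le K}\|W+T_I\|,\quad\text{where }T_I:=\sum_{i\in I}T_i,\qquad\text{and with}\qquad V_*:=\max_{1\le i\le N}\|W+T_i\|.
\]
The empty set is allowed, so $V_0=\|W\|$. The accuracy is governed by
\[
L:=\min\Big\{N,\ \frac N{r_2}+r_3+\log N\Big\}^{1/(20p^2)} .
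\]
The minimum is at least $\log N$, so $L\to\infty$ as $N\to\infty$, uniformly over all laws. For symmetric tensors the minimum is at least $\sqrt N$.

\begin{theorem}\label{thm:main}
Let $p\ge3$. For every integer $1\le K\le L^2$,
\begin{equation}\label{eq:main}
\big|\E\|S\|-\E V_K\big|\lesssim\frac{\se}{\sqrt K},\qquad \E\big|\|S\|-V_K\big|\lesssim\frac{\se}{\sqrt K}+\sigma\sqrt N .
\end{equation}
If $X$ is Gaussian and any two of its factors are either identical or independent, then
\begin{equation}\label{eq:single}
\big|\E\|S\|-\E V_*\big|\lesssim\frac{\se}{L},\qquad \E\big|\|S\|-V_*\big|\lesssim\frac{\se}{L}+\sigma\sqrt N .
\end{equation}
\end{theorem}

The term $\sigma\sqrt N=\sg/\sqrt{r_1}$ accounts for the fluctuations of $\|W\|$ and is negligible once $r_1\to\infty$. If $X$ is Gaussian, with any correlation between its factors, then $\E V_1\gtrsim\se$ for large $N$ by Lemma~\ref{lem:lower}. The errors are then relative errors. In particular, for large $N$ the lower bound of \cite{CS} does not need independent factors; see \cite{CScross} for $p=2$.

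\begin{remark}[The two extreme regimes]\label{rem:extreme}
For all laws satisfying \eqref{eq:subg}, the proof also yields
\begin{equation}\label{eq:extreme}
\big|\E\|S\|-\E\|W\|\big|\lesssim\sj+\se/L,\qquad \E\Big|\|S\|-\max_{i\le N}\prod_{k=1}^p|X_i^{(k)}|\Big|\lesssim\sg+\se/L .
\end{equation}
So when one term of \eqref{eq:CS} dominates, the norm is that of the Gaussian tensor or that of the largest summand, with constant one.
\end{remark}

\begin{remark}[Related work and the case $p=2$]
Bounds for empirical $p$-th moments of marginals appear in \cite{GR,ALPT,V11,Z}. The sharp sub-Gaussian orders are due to \cite{ACS,CS}; see \cite{AV} for a shorter proof in the symmetric case and \cite{CSF} for the Frobenius norm. Exact constants for non-isotropic sample covariances are studied in \cite{Han,BCSH}, by Gaussian min--max theorems and by free probability.

The conclusion of Theorem~\ref{thm:main} is false for $p=2$. For standard Gaussian data with $N=d$ we have $\|S\|/N\to3$. On the other hand, $W$ is then a GOE matrix and $T_I$ is a critical finite-rank perturbation of it, so $V_K/N\to2$ for each fixed $K$, by \cite{BGN11} and Gaussian concentration.
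\end{remark}

\subsection{Explicit limits}\label{sub:limits}

Let $\xi(q)$ be the covariance of the $p$-th powers of two jointly Gaussian standard variables with correlation $q$. By the Hermite expansion, with $(-1)!!=1$,
\[
\xi(q)=\sum_{\substack{1\le j\le p\\ p-j\text{ even}}}j!\binom pj^2\big((p-j-1)!!\big)^2q^j .
\]
Thus $\xi(q)=9q+6q^3$ for $p=3$, and $\xi(q)=72q^2+24q^4$ for $p=4$. Set $\GS(1):=0$ and, for $0\le s<1$,
\[
\GS(s):=\inf_\phi\mathcal P_s(\phi),\qquad \mathcal P_s(\phi):=\frac12\Big\{\xi'(s)\phi(s)+\int_s^1\Big(\xi''(q)\phi(q)+\frac1{\phi(q)}\Big)dq\Big\}.
\]
The infimum is over continuous, concave, nonincreasing $\phi:[s,1]\to(0,\infty)$.

\begin{theorem}[Bai--Yin law for tensors]\label{thm:BY}
Let $p\ge3$ and let $X,X_1,\dots,X_N$ be i.i.d.\ $\mathcal N(0,I_d)$. Suppose that $d,N\to\infty$ and $(d^{p-1}/N)^{1/2}\to\lambda\in[0,\infty)$. Then, in $L_1$,
\[
\sqrt{\frac Nd}\,\Big\|\frac1N\sum_{i=1}^NX_i^{\otimes p}-\E X^{\otimes p}\Big\|\longrightarrow\Lambda(\lambda):=\max_{0\le s\le1}\big\{\lambda s^{p/2}+\GS(s)\big\}.
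\]
The number
\[
\lambda_p:=\min_{0<s\le1}\frac{\GS(0)-\GS(s)}{s^{p/2}}
\]
is positive. The convex function $\Lambda$ is constant on $[0,\lambda_p]$ and has a strictly positive right derivative at $\lambda_p$. In particular, $\E\|S\|/\E\|W\|\to1$ if and only if $\lambda\le\lambda_p$.
\end{theorem}

When $d^{p-1}/N\to\infty$, \eqref{eq:extreme} gives $\|S\|/d^{p/2}\to1$. For $p=3$, a numerical evaluation (not used below) gives $\GS(0)\approx5.19$ and $\lambda_3\approx3.99$, which places the transition near $N=d^2/16$.

The next result concerns the regime in which \cite{CS} found an extra logarithmic factor.

\begin{theorem}[The logarithmic transition]\label{thm:log}
Let $p\ge3$ and let the factors $X^{(k)}\sim\mathcal N(0,I_{d_k})$ be independent. Suppose that $d_3,\dots,d_p$ are fixed and that $N,d_1,d_2\to\infty$, with $d_1/d_2$ converging in $(0,\infty)$. Put $\omega:=\big(2\log N/(p-2)\big)^{p-2}$. Then $\|S\|/\mathsf b\to1$ in $L_1$, where
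\[
\mathsf b:=\begin{cases}\sqrt N\,\big(\sqrt{d_1}+\sqrt{d_2}\big)&\text{if }N\ge\omega\sqrt{d_1d_2},\\[3pt]
\sqrt{(N+\omega d_1)(N+\omega d_2)/\omega}&\text{if }N<\omega\sqrt{d_1d_2}.\end{cases}
\]
\end{theorem}

\begin{remark}
Other results on Gaussian tensors transfer in the same way. For independent factors $\mathcal N(0,I_d)$ with $d\to\infty$ and $N/d^{p-1}\to\infty$, combining \eqref{eq:extreme} with \cite{DM,BS} gives $\E\|S\|/\sqrt{Nd}\to\sqrt p\,E_0(p)$, where $E_0(p)$ is the ground state energy of the pure spherical $p$-spin model. For general laws, Theorem~\ref{thm:main} reduces the problem to a Gaussian tensor with a perturbation of bounded rank; we do not evaluate that norm in general.
\end{remark}

\subsection{Multi-product empirical processes}\label{sub:process}

Now let $X=(X^{(1)},\dots,X^{(p)})$ take values in any product of measurable spaces. Let $\F^{(k)}$ be a finite class of functions of $X^{(k)}$, and write $d_{\psi_2}(\F^{(k)})$ for the largest $\psi_2$-norm of its members. Let $\F$ be the class of products $f(x)=\prod_kf^{(k)}(x^{(k)})$ with $f^{(k)}\in\F^{(k)}$. Define
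\[
Z:=\max_{f\in\F}\sum_{i=1}^N\big(f(X_i)-\E f(X)\big),\qquad M_m:=\max_{|I|\le m}\max_{f\in\F}\Big(W(f)+\sum_{i\in I}f(X_i)\Big),
\]
where $W$ is a centered Gaussian process with covariance $N\,\mathrm{Cov}(f(X),f'(X))$, independent of the sample.

\begin{theorem}\label{thm:process}
Let $D\ge\max\{1,\log|\F|\}$ and $\bar\sigma:=\prod_kd_{\psi_2}(\F^{(k)})$. For an integer $m\ge0$, put
\[
b:=\Big(\frac D{m+1}+\log\Big(e+\frac N{m+1}\Big)\Big)^{p/2},\qquad \Delta:=(ND^2)^{1/3}+\sqrt{Nh(m)}+b\big(D+h(m)\big).
\]
Then
\[
\E M_0-C\bar\sigma\Delta\le\E Z\le\E M_m+C\bar\sigma\Delta ,
\]
and, for every integer $0\le K\le m$,
\[
\E(M_K-Z)_+\lesssim\bar\sigma\Big(\Delta+\sqrt N\,(1+K\log N)^{(p+1)/2}\Big).
\]
\end{theorem}

\begin{remark}
For $m=0$ this is a Gaussian approximation of the type developed in \cite{Cha,CCK}. Its error contains $D^{1+p/2}$, which is too large in the critical regime $N\asymp D^{p-1}$. Taking $m$ somewhat smaller than $D/\log(N/D)$ makes $\Delta=o(\sqrt{ND})$ whenever $\log N\ll D\ll N$. The idea of a Gaussian bulk competing with a big jump goes back to Nagaev \cite{Nag} for real variables with stretched-exponential tails. A few-big-jumps principle for large deviations in fixed dimension is proved in \cite{GPT}. Separating large from small coordinates is also central to \cite{ALPT,V11,Men,CS}.
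\end{remark}

\section{Sums of simple random tensors}\label{sec:tensors}

In this section we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:process} and two propositions. We then prove the propositions and compute the limits in Subsection~\ref{sub:limits}.

We may assume that all the spaces are finite-dimensional. Indeed, if each factor is projected onto more and more leading eigenvectors of its covariance, then $T_i$ and $W$ converge in mean square in the Hilbert tensor product, and the effective ranks converge.

We need a priori bounds that also apply to linear images of the factors. Such images satisfy \eqref{eq:subg} with the same $\kappa$. Write $\sigma_k:=\|\Sigma^{(k)}\|^{1/2}$, $\tau_k:=\Tr(\Sigma^{(k)})^{1/2}$, and
\[
A_k(m):=\max_{|I|\le m}\sup_{|v|=1}\Big(\sum_{i\in I}\langle X_i^{(k)},v\rangle^2\Big)^{1/2}.
\]
Note that $A_k(1)=\max_i|X_i^{(k)}|$. By the Cauchy--Schwarz inequality,
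\begin{equation}\label{eq:sparse}
\max_{|I|\le m}\|T_I\|\le A_1(m)A_2(m)\prod_{k\ge3}A_k(1).
\end{equation}
The following lemma, proved in Appendix~\ref{app}, does not require the effective ranks to be ordered.

\begin{lemma}\label{lem:apriori}
For every integer $m\ge0$ and every $t\ge0$,
\begin{gather}
\P\Big(A_k(m)>C\big(\tau_k+\sigma_k\sqrt{h(m)+t}\big)\Big)\le e^{-t},\label{eq:A}\\
\big(\E\|W\|^2\big)^{1/2}\lesssim\sqrt N\sum_k\tau_k\prod_{l\ne k}\sigma_l,\label{eq:W}\\
\E\|S\|+\|V_m\|_{L_2}\lesssim\sqrt N\sum_k\tau_k\prod_{l\ne k}\sigma_l+\prod_{k\le2}\big(\tau_k+\sigma_k\sqrt{h(m)+\log N}\big)\prod_{k\ge3}\big(\tau_k+\sigma_k\sqrt{\log N}\big).\label{eq:Q}
\end{gather}
\end{lemma}

From now on we normalize the original factors so that $\|\Sigma^{(k)}\|=1$, and we put $\rho:=r_2+\log N$. If $h(m)\le\rho$, the right-hand side of \eqref{eq:Q} is $O(\se)$.

Let $\Gamma_k:H^{(k)}\to\R^n$ be matrices with i.i.d.\ $\mathcal N(0,1/n)$ entries, independent of each other and of everything else. A tilde indicates that $\Gamma_1\otimes\cdots\otimes\Gamma_p$ has been applied to every tensor. For example, $\widetilde V_m=\max_{|I|\le m}\|\widetilde W+\widetilde T_I\|$.

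\begin{proposition}[Dimension reduction]\label{prop:proj}
If $h(m)\le\rho\le n$, then
\[
\E\big|\|\widetilde S\|-\|S\|\big|+\E\big|\widetilde V_m-V_m\big|\lesssim\se\sqrt{\rho/n}.
\]
\end{proposition}

\begin{proposition}[Few jumps suffice]\label{prop:few}
Let $N$ be large enough in terms of $p$ and $\kappa$, and suppose that $r_2>N^{1/(2p)}$. Let $m\ge L^2$ be an integer with
\begin{equation}\label{eq:u}
h(m)+m\log L\le u:=r_2/L^8 .
\end{equation}
Then, for $1\le K\le L^2$,
\begin{equation}\label{eq:few}
\E V_m\le\E V_K+C\se/\sqrt K,\qquad \E\max_{|I|\le m}\|T_I\|\le\E\max_i\|T_i\|+C\se/L .
\end{equation}
Under the hypothesis of \eqref{eq:single}, we also have $\E V_m\le\E V_*+C\se/L$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} and of \eqref{eq:extreme}]
For bounded $N$, both $L$ and $K$ are bounded and the claims follow from Lemma~\ref{lem:apriori}. So assume that $N$, and hence $L$, is large. We will repeatedly use $L\le N^{1/(20p^2)}$.

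Take $n=\lceil L^2\rho\rceil$ and let $\mathcal N$ be a $1/L$-net of the unit sphere of $\R^n$. The maximum of a $p$-linear form $A$ over $\mathcal N^p$ lies between $(1-p/L)\|A\|$ and $\|A\|$. Conditionally on the $\Gamma_k$, apply Theorem~\ref{thm:process} to
\[
\F^{(k)}=\{x\mapsto\langle\Gamma_kx,v\rangle:v\in\mathcal N\},\qquad D=L^3\rho .
\]
The associated Gaussian process is the restriction of $\widetilde W$ to $\mathcal N^p$. Inequality \eqref{eq:chevet} below gives $\E\|\Gamma_k(\Sigma^{(k)})^{1/2}\|\le1+\sqrt{r_k/n}$, and $r_k\le n$ for $k\ge2$. Hence
\[
\E\bar\sigma\lesssim\chi:=1+\sqrt{r_1/n}.
\]
Suppose that $h(m)\le\rho$. By Proposition~\ref{prop:proj} and \eqref{eq:Q}, each of the differences $Z-\|S\|$ and $M_j-V_j$, for $0\le j\le m$, has $L_1$-norm $O(\se/L)$. With $\delta:=\se/L+\chi\Delta$, we obtain
\begin{gather}
\E V_0-C\delta\le\E\|S\|\le\E V_m+C\delta,\label{eq:sand1}\\
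\E(V_j-\|S\|)_+\lesssim\delta+\chi\sqrt N(1+j\log N)^{(p+1)/2},\qquad 0\le j\le m.\label{eq:sand2}
\end{gather}
To combine these bounds we use the identity
\begin{equation}\label{eq:abs}
\E\big|\|S\|-V\big|=\E\|S\|-\E V+2\,\E(V-\|S\|)_+ .
\end{equation}

\smallskip\noindent\textbf{Case 1: $r_2\le N^{1/(2p)}$.}
Take $m=0$. Then $D\lesssim L^3N^{1/(2p)}$ and $b\lesssim D^{p/2}$, so
\[
\Delta\lesssim(ND^2)^{1/3}+D^{1+p/2}\lesssim L^{3p}N^{4/9}\le\sqrt N/L .
\]
Since $\chi\le2\sqrt{r_1}$, we get $\delta\lesssim\se/L$. Also $\chi\sqrt N\le\sqrt N+\sg/L$. Thus \eqref{eq:sand1}--\eqref{eq:abs} give
\[
\big|\E\|S\|-\E V_0\big|\lesssim\se/L,\qquad \E\big|\|S\|-V_0\big|\lesssim\se/L+\sqrt N .
\]
Both $V_K$ and $V_*$ differ from $V_0$ by at most $K\max_i\|T_i\|$. By \eqref{eq:A}, the mean of this quantity is at most
\[
CK\sj\lesssim L^2N^{1/4}\sqrt{r_1\log N}\lesssim\sg/L .
\]
This proves \eqref{eq:main}, \eqref{eq:single} and the first bound in \eqref{eq:extreme}. The second bound in \eqref{eq:extreme} holds because $\se\lesssim\sg$.

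\smallskip\noindent\textbf{Case 2: $r_2>N^{1/(2p)}$.}
Now $\rho\asymp r_2$ and $\chi\lesssim\sqrt{r_1/r_2}$. Put
\[
\alpha:=N/r_2,\qquad \ell:=\log(e+\alpha),\qquad m:=\big\lfloor r_2/(L^9\ell)\big\rfloor .
\]
For large $N$ we have $m\ge L^2$ and $\log(e+N/m)\lesssim\ell\log L$, so \eqref{eq:u} holds. In particular $h(m)\le\rho$. Moreover $b\lesssim(L^{12}\ell)^{p/2}$, and therefore
\[
\chi\Delta\lesssim\sqrt{r_1r_2}\,\big(L^2\alpha^{1/3}+L^{6p+3}\ell^{p/2}\big)+\sg/L^4 .
\]
Let $\nu:=\alpha+r_3+\log N$. Then $\alpha^{1/3}+\ell^{p/2}\lesssim\nu^{1/3}$. Because there is a third factor,
\[
\se\ge\sqrt{r_1r_2}\,\big(\sqrt\alpha+\sqrt{r_3+\log N}\big)\ge\sqrt{r_1r_2\,\nu}.
\]
Since $\nu\ge L^{20p^2}$, it follows that $\chi\Delta\lesssim L^{6p+3}\nu^{-1/6}\se+\sg/L^4\lesssim\se/L$. For $j\le L^2$, the last term of \eqref{eq:sand2} is at most $C\sg\,r_2^{-1/2}(L^2\log N)^{(p+1)/2}\lesssim\sg/L$. Hence
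\begin{equation}\label{eq:sand3}
\E\|S\|\le\E V_m+C\se/L,\qquad \E(V_j-\|S\|)_+\lesssim\se/L\quad(0\le j\le L^2).
\end{equation}
Proposition~\ref{prop:few} and \eqref{eq:abs} now give \eqref{eq:main}. Since $V_*\le V_1$, they also give \eqref{eq:single}. Finally, \eqref{eq:extreme} follows from \eqref{eq:sand3}, the second bound in \eqref{eq:few}, the estimates $\E\|W\|\lesssim\sg$ and $\E\max_i\|T_i\|\lesssim\sj$, and the inequalities
\[
V_m\le\|W\|+\max_{|I|\le m}\|T_I\|,\qquad V_1\ge\max_i\|T_i\|-\|W\| .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:proj}}

Let $\mathcal K$ be a compact symmetric subset of a Euclidean space. Write $R=\max_{x\in\mathcal K}|x|$ and $w(\mathcal K)=\E\max_{x\in\mathcal K}\langle g,x\rangle$, where $g$ is standard Gaussian. For $x,x'\in\mathcal K$ and unit vectors $y,y'\in\R^n$,
\[
|x\otimes y-x'\otimes y'|^2=|x-x'|^2+\langle x,x'\rangle|y-y'|^2\le|x-x'|^2+R^2|y-y'|^2 .
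\]
For a matrix $\Gamma$ with $n$ rows and i.i.d.\ $\mathcal N(0,1/n)$ entries, the Sudakov--Fernique inequality therefore gives the Chevet--Gordon bound \cite{Gor}
\begin{equation}\label{eq:chevet}
\E\max_{x\in\mathcal K}|\Gamma x|\le R+w(\mathcal K)/\sqrt n .
\end{equation}
Testing on one point of norm $R$ and using $(1-t)_+\le|1-t^2|$ shows that $\E(R-\max_{\mathcal K}|\Gamma x|)_+\le R\sqrt{2/n}$. By symmetry of $\mathcal K$ we have $R\lesssim w(\mathcal K)$. Consequently,
\begin{equation}\label{eq:radius}
\E\Big|\max_{x\in\mathcal K}|\Gamma x|-R\Big|\lesssim w(\mathcal K)/\sqrt n .
\end{equation}

Apply the projections one at a time, in the order $k=p,p-1,\dots,1$. Let $\mathcal A$ be either $\{S\}$ or $\{W+T_I:|I|\le m\}$, with $\Gamma_{k+1},\dots,\Gamma_p$ already applied. Let $\mathcal K\subset H^{(k)}$ consist of all vectors obtained from some $A\in\mathcal A$ by inserting unit vectors in every slot other than $k$. Then $R=\max_{A\in\mathcal A}\|A\|$, while $\max_{\mathcal K}|\Gamma_kx|$ is the same maximum after $\Gamma_k$ is applied. By \eqref{eq:radius}, it suffices to prove that $\E w(\mathcal K)\lesssim\sqrt\rho\,\se$.

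The quantity $\max_{\mathcal K}\langle g,x\rangle$ is precisely $\|S\|$, respectively $V_m$, for the tuple
\[
\big(X^{(1)},\dots,X^{(k-1)},\ \langle X^{(k)},g\rangle,\ \Gamma_{k+1}X^{(k+1)},\dots,\Gamma_pX^{(p)}\big).
\]
Apply \eqref{eq:Q} to this tuple, conditionally on $g$ and the projections. The right-hand side of \eqref{eq:Q} is linear, with nonnegative coefficients, in each pair $(\sigma_l,\tau_l)$. These pairs are independent, so on taking expectations we may replace them by upper bounds for their means. Such bounds are
\[
(1,\sqrt{r_l})\ \text{ for }l<k,\qquad(\sqrt{r_k},\sqrt{r_k})\ \text{ for }l=k,\qquad(2,\sqrt{r_l})\ \text{ for }l>k .
\]
The last one uses \eqref{eq:chevet} and $r_l\le r_2\le n$; this is why the first factor is projected last. For $k\ge2$ we obtain $\E w(\mathcal K)\lesssim\sqrt{r_k}\,\se\le\sqrt\rho\,\se$. For $k=1$ we obtain
\[
\E w(\mathcal K)\lesssim\sqrt{Nr_1r_2}+\sqrt{r_1\rho}\prod_{l\ge2}(r_l+\log N)^{1/2}\le\sqrt\rho\,\se .
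\]
This proves the proposition.\qed

\subsection{Proof of Proposition \ref{prop:few}}

Since $r_2>N^{1/(2p)}$, we have $u\ge L^5\log N$ for large $N$. By \eqref{eq:A} and \eqref{eq:u}, the event $\Omega_0$ on which
\[
A_k(m)\le C\sqrt{r_k}\quad(k=1,2),\qquad A_k(1)\le C\sqrt{r_k+\log N}\quad(1\le k\le p)
\]
has probability $1-O(1/N)$. The variables $V_m$ and $\max_{|I|\le m}\|T_I\|$ have $L_2$-norm $O(\se)$. Hence an event of probability $O(1/N)$ contributes $O(\se/\sqrt N)=O(\se/L)$ to their means and can be discarded. The proposition is a consequence of three claims.

\smallskip\noindent\textbf{Claim I.} If $r_3\ge L^2\log N$, then $\E V_m\le\E V_K+C\sj/\sqrt K$.

\smallskip\noindent\textbf{Claim II.} If $r_3<L^2\log N$, then $\E V_m\le\E V_1+C\se/L$. The second bound in \eqref{eq:few} holds for all $r_3$.

\smallskip\noindent\textbf{Claim III.} Under the hypothesis of \eqref{eq:single}, $\E V_m\le\E V_*+C\se/L$.

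\medskip\noindent\textbf{Proof of Claim I.}
Fix $I$ with $K<|I|\le m$ and unit vectors $v_1,\dots,v_p$. Let $J\subset I$ consist of $K$ indices with the largest values of $|\langle X_i^{(3)},v_3\rangle|$. On $I\setminus J$ these values are at most $A_3(K)/\sqrt K$. Bounding $T_{I\setminus J}(v_1,\dots,v_p)$ by the Cauchy--Schwarz inequality in the first two factors gives
\[
V_m\le V_K+K^{-1/2}A_1(m)A_2(m)A_3(K)\prod_{k\ge4}A_k(1).
\]
Here $h(m)\le r_2$ and $h(K)\lesssim L^2\log N\le r_3$. By \eqref{eq:A} and H\"older's inequality, the product of the $A_k$ has mean $O(\sj)$.

\medskip\noindent\textbf{Proof of Claim II.}
We freeze the last $p-2$ slots. What remains is a matrix with many rank-one perturbations, and we show that these hardly interact.

\emph{Step 1: few matrices are needed.}
For $k\ge3$, let $P_k$ be the spectral projection of $\Sigma^{(k)}$ onto the eigenvalues that are at least $L^{-2}$. Its rank is at most $L^2r_k\le L^4\log N$. Put $W'(v_1,\dots,v_p)=W(v_1,v_2,P_3v_3,\dots,P_pv_p)$. By telescoping, $W-W'$ is a sum of $p-2$ Gaussian tensors. Each is associated with a tuple in which some factor of index $k\ge3$ has $\sigma_k\le1/L$. So \eqref{eq:W} gives
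\[
\E\|W-W'\|\lesssim\sqrt N\big(\sqrt{r_1}/L+\sqrt{r_3}\big)\lesssim\sg/L .
\]
Let $\mathcal B$ be the set of matrices $W(\cdot,\cdot,v_3',\dots,v_p')$, where $v_k'$ ranges over a $1/L$-net of the unit ball of the range of $P_k$. Then $\log|\mathcal B|\le L^5\log N\le u$. For unit vectors $v_3,\dots,v_p$, the matrix $W(\cdot,\cdot,v_3,\dots,v_p)$ lies within
\[
\vartheta:=\|W-W'\|+p\|W\|/L
\]
of $\mathcal B$, and $\E\vartheta\lesssim\sg/L$. We now condition on $W$, so that $\mathcal B$ is deterministic.

\emph{Step 2: approximate orthogonality.}
Put $\epsilon=\se/L$. For $B\in\mathcal B$, let $\widehat B=\left(\begin{smallmatrix}0&B\\B^\top&0\end{smallmatrix}\right)$ act on $H^{(1)}\oplus H^{(2)}$; its largest eigenvalue is $\|B\|$. Consider the grid $z=\|B\|+j\epsilon$, where $1\le j\le C_1L$ is an integer and $C_1$ is a large constant. The resolvent $R=(z-\widehat B)^{-1}$ is positive definite, with $\|R\|\le1/\epsilon$.

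Let $x_i=X_i^{(1)}/\sqrt{r_1}$ and $y_i=X_i^{(2)}/\sqrt{r_2}$, and let $U_i$ be the matrix with the two columns $(x_i,0)$ and $(0,y_i)$. For $|I|\le m$, let $U$ be the concatenation of $(U_i)_{i\in I}$. On $\Omega_0$ we have $\|U\|\lesssim1$. Put $Q=U^\top RU$, and let $Q_0$ be its block-diagonal part, with blocks $U_i^\top RU_i$. We show that, on $\Omega_0$ and outside an event of probability $O(1/N)$,
\begin{equation}\label{eq:off}
\|Q-Q_0\|\lesssim\epsilon^{-1}\sqrt{u/r_2}=\epsilon^{-1}L^{-4}\qquad\text{for all }B,\ z\text{ and }I .
\end{equation}

We use decoupling, as in \cite{ALPT}. For a unit vector $a=(a_i)_{i\in I}$ with $a_i\in\R^2$, put $\zeta_J=\sum_{i\in J}U_ia_i$. Then
\[
a^\top(Q-Q_0)a=4\cdot2^{-|I|}\sum_{J\subset I}\langle\zeta_J,R\zeta_{I\setminus J}\rangle .
\]
Given $(X_i)_{i\notin J}$, each inner product is a sum of independent centered variables. By \eqref{eq:subg}, its $\psi_2$-norm is $O(r_2^{-1/2}\epsilon^{-1}|\zeta_{I\setminus J}|)$. It suffices to let $a$ range over a $1/4$-net, which leaves $e^{O(u)}$ choices of $(B,z,I,J,a)$. A union bound shows that, with probability at least $1-e^{-u}\ge1-1/N$, all these inner products are $O(\sqrt{u/r_2}\,\epsilon^{-1}|\zeta_{I\setminus J}|)$. Since $|\zeta_{I\setminus J}|\le\|U\|$, this proves \eqref{eq:off}.

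\emph{Step 3: from one perturbation to many.}
Assume that $\Omega_0$ and \eqref{eq:off} hold. Fix $I$ and unit vectors $v_3,\dots,v_p$, and choose $B\in\mathcal B$ within $\vartheta$ of $W(\cdot,\cdot,v_3,\dots,v_p)$. We have $T_i(\cdot,\cdot,v_3,\dots,v_p)=w_i\,x_i\otimes y_i$ for scalars $|w_i|\lesssim\sj$. Set
\[
\mu:=\max\Big\{\|B\|,\ \max_{i\in I}\|B+w_i\,x_i\otimes y_i\|\Big\}\le V_1+\vartheta .
\]
Since $0\le\mu-\|B\|\lesssim\sj$, some grid point satisfies $\mu\le z\le\mu+\epsilon$. Let $\mathsf D$ be block diagonal with blocks $\mathsf D_i=w_i\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For each $i\in I$ we have $\widehat B+U_i\mathsf D_iU_i^\top\preceq z$, that is, $R^{1/2}U_i\mathsf D_iU_i^\top R^{1/2}\preceq1$.

For any matrix $Y$ and symmetric matrix $A$, the matrices $YAY^\top$ and $(Y^\top Y)^{1/2}A(Y^\top Y)^{1/2}$ have the same nonzero eigenvalues. Applied to each block, this gives $Q_0^{1/2}\mathsf DQ_0^{1/2}\preceq1$. Now $\|Q\|,\|Q_0\|\lesssim1/\epsilon$, and $\|Q^{1/2}-Q_0^{1/2}\|\le\|Q-Q_0\|^{1/2}$ for positive semidefinite matrices. By \eqref{eq:off},
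\[
Q^{1/2}\mathsf DQ^{1/2}\preceq1+\gamma,\qquad\text{where }0\le\gamma\lesssim\sj\,\epsilon^{-1}L^{-2}\le1/L .
\]
The same fact about eigenvalues, with $Y=R^{1/2}U$, yields $\widehat B+(1+\gamma)^{-1}U\mathsf DU^\top\preceq z$. Since $\|U\mathsf DU^\top\|\lesssim\sj$, we conclude that
\[
\Big\|B+\sum_{i\in I}w_i\,x_i\otimes y_i\Big\|\le z+C\gamma\sj\le\mu+C\se/L .
\]
Thus $V_m\le V_1+2\vartheta+C\se/L$, which gives the first assertion. For the second, run Steps 2 and 3 with $W$ replaced by $0$, $\mathcal B=\{0\}$ and $\vartheta=0$. The assumption on $r_3$ was used only in Step 1.

\medskip\noindent\textbf{Proof of Claim III.}
Group identical factors into blocks; distinct blocks are independent. The tensors $W+T_I$ are symmetric within each block. A symmetric form on a Hilbert space attains its norm on the diagonal \cite{Ban}. Applying this block by block, we may compute $\|W+T_I\|$ using only those $v=(v_1,\dots,v_p)$ that are constant on blocks.

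Let $\mathcal L\subset\{1,\dots,p\}$ be the union of the blocks that contain $1$ or $2$. Consider a nonempty set $I$, an index $i\in I$, and a family $a=(a^{(k)})_{k\in\mathcal L}$ of unit vectors in $\R^I$ that is constant on blocks. Define the tuple $X_{i,a}$ by
\[
X_{i,a}^{(k)}=\sum_{j\in I}a_j^{(k)}X_j^{(k)}\quad(k\in\mathcal L),\qquad X_{i,a}^{(k)}=X_i^{(k)}\quad(k\notin\mathcal L),
\]
and let $T_{i,a}$ be the tensor product of its components. Since $|\mathcal L|\ge2$, for $v$ constant on blocks we have
\[
|T_I(v)|\le\prod_{k\in\mathcal L}\Big(\sum_{j\in I}\langle X_j^{(k)},v_k\rangle^2\Big)^{1/2}\max_{i\in I}\prod_{k\notin\mathcal L}|\langle X_i^{(k)},v_k\rangle|=\max_{i,a}|T_{i,a}(v)| .
\]
Every factor with index in $\mathcal L$ equals $X^{(1)}$ or $X^{(2)}$. So, on $\Omega_0$, restricting the $a^{(k)}$ to $1/L$-nets costs $O(\sj/L)$. Therefore, on $\Omega_0$,
\[
V_m\le\max_{\pm,I,i,a}\|\pm W+T_{i,a}\|+C\sj/L,
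\]
where the maximum has $e^{O(u)}$ terms by \eqref{eq:u}.

For a deterministic tensor $A$, put $\Psi(A):=\E\|W+A\|$. The law of $W$ is symmetric and $\mathrm{Var}\,W(v)\lesssim N$ for unit vectors. Gaussian concentration, conditionally on the sample, gives
\[
\E_W\max_{\pm,I,i,a}\|\pm W+T_{i,a}\|\le\max_{I,i,a}\Psi(T_{i,a})+C\sqrt{Nu},\qquad\sqrt{Nu}\le\sg/L^4 .
\]

It remains to replace $T_{i,a}$ by $T_i$. Let $\pi_k$ be the nearest-point projection onto the ball of radius $C\sqrt{r_k+\log N}$ in $H^{(k)}$, with $C$ as in the definition of $\Omega_0$. Put
\[
\Phi(x):=\Psi\big(\pi_1x^{(1)}\otimes\cdots\otimes\pi_px^{(p)}\big).
\]
On $\Omega_0$ we have $\Phi(X_{i,a})=\Psi(T_{i,a})$ and $\Phi(X_i)=\Psi(T_i)$. As a function of $(x^{(k)})_{k\in\mathcal L}$, the map $\Phi$ is $O(\sj/\sqrt{r_2})$-Lipschitz. Given all factors outside $\mathcal L$, the tuples $X_{i,a}$ and $X_i$ have the same Gaussian law, whose covariance has norm at most $p$. Thus $\Phi(X_{i,a})$ and $\Phi(X_i)$ concentrate around the same conditional mean, and
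\[
\E\max_{I,i,a}\big|\Phi(X_{i,a})-\Phi(X_i)\big|\lesssim\sj\sqrt{u/r_2}=\sj/L^4 .
\]
Altogether, $\E V_m\le\E\max_i\Psi(T_i)+C\se/L\le\E V_*+C\se/L$.\qed

\subsection{Proofs of Theorems \ref{thm:BY} and \ref{thm:log}}

In both models, rotation invariance gives $\Psi(T_i)=\Theta(\|T_i\|)$, where $\Theta(t):=\E\|W+t\,e_1\otimes\cdots\otimes e_1\|$. The function $\Theta$ is even, convex and $1$-Lipschitz, hence nondecreasing on $[0,\infty)$. By Gaussian concentration,
\[
\E\Big|V_*-\Theta\big(\max_i\|T_i\|\big)\Big|\lesssim\min\big\{\sqrt{N\log N},\ \sqrt N+\sj\big\}.
\]
The first bound is $o(\se)$ if $r_1>(\log N)^2$. The second is $o(\se)$ otherwise, because then $\sj=o(\sqrt N)$ and $r_1\to\infty$. So \eqref{eq:single} gives
\begin{equation}\label{eq:Theta}
\E\Big|\|S\|-\Theta\big(\max_i\|T_i\|\big)\Big|=o(\se).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:BY}]
Here $\se/\sqrt{Nd}$ is bounded, and $\max_i|X_i|^p/\sqrt{Nd}\to\lambda$ in $L_1$ by Gaussian concentration. Let $H(v):=W(v,\dots,v)/\sqrt{Nd}$ for unit $v\in\R^d$. This process has covariance $\xi(\langle v,v'\rangle)/d$. By \eqref{eq:Theta} and \cite{Ban}, it suffices to show that
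\begin{equation}\label{eq:spiked}
\E\max_{|v|=1}\big|H(v)+\lambda\langle v,e_1\rangle^p\big|\longrightarrow\Lambda(\lambda).
\end{equation}
We slice the sphere according to the overlap with $e_1$, as is done for tensor PCA in \cite{JLM}.

We need the following form of the ground state formula of Chen and Sen \cite[Theorem 1]{ChSen}; see also \cite{JT}. Let $\zeta$ be a polynomial of degree at least two with nonnegative coefficients. The maximum of a centered Gaussian process on the unit sphere of $\R^n$ with covariance $\zeta(\langle y,y'\rangle)/n$ converges in $L_1$ to
\begin{equation}\label{eq:CSformula}
\min_\varphi\frac12\Big\{\zeta'(0)\varphi(0)+\int_0^1\Big(\zeta''\varphi+\frac1\varphi\Big)\Big\},
\end{equation}
where $\varphi:[0,1]\to(0,\infty)$ is continuous, concave and nonincreasing. In the notation of \cite{ChSen}, $\varphi(q)=L-\int_0^q\alpha$. The constant term of $\zeta$ is negligible. The linear term is a Gaussian external field, which by rotation invariance is asymptotically equivalent to a deterministic field of strength $\sqrt{\zeta'(0)}$.

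On the slice $v=(\pm\sqrt s,\sqrt{1-s}\,y)$, with $y$ a unit vector in $\R^{d-1}$ and $s<1$, the process $H$ corresponds to $\zeta(q)=\xi(s+(1-s)q)$. The substitution $\phi(s+(1-s)q)=(1-s)\varphi(q)$ turns \eqref{eq:CSformula} into $\GS(s)$. Hence the maxima of $H$ and of $-H$ on this slice converge to $\GS(s)$ in $L_1$, and this is trivially true for $s=1$. The process $H$ is $p\|W\|/\sqrt{Nd}$-Lipschitz, and this constant has bounded mean by \eqref{eq:W}. It follows that $\GS$ is continuous on $[0,1]$, and that finitely many slices approximate the maximum in \eqref{eq:spiked} to any given accuracy. This proves \eqref{eq:spiked}.

We turn to the transition. Let $\phi$ attain $\GS(0)$, so that $\GS(0)=\mathcal P_0(\phi)>0$. Since $\phi$ is nonincreasing, $\xi'(s)\phi(s)\le\xi'(0)\phi(0)+\int_0^s\xi''\phi$. Therefore
\[
\mathcal P_0(\phi)-\mathcal P_s(\phi)\ge\frac{s}{2\phi(0)} .
\]
Concavity gives $\phi(q)\ge(1-q)\phi(0)$, so Taylor's formula yields $2\mathcal P_0(\phi)\ge\phi(0)\xi(1)$. Thus
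\[
\GS(0)-\GS(s)\ge\frac{\xi(1)}{4\,\GS(0)}\,s .
\]
Because $p>2$, the ratio defining $\lambda_p$ is positive and tends to infinity as $s\downarrow0$. It therefore attains a positive minimum at some $s_p>0$. By the definition of $\lambda_p$, we have $\Lambda(\lambda)=\GS(0)$ for $\lambda\le\lambda_p$, and $\Lambda(\lambda)\ge\GS(0)+s_p^{p/2}(\lambda-\lambda_p)$ for all $\lambda$. Finally, $\E\|W\|/\sqrt{Nd}\to\Lambda(0)$ by \eqref{eq:spiked}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
The quantities $\mathsf b$, $\se$ and $\sqrt{Nd_1}+\sqrt{\omega d_1d_2}$ have the same order. Put $t:=\sqrt{\omega d_1d_2}$. We first show that $\max_i\|T_i\|=t+o(\se)$ in $L_1$. If $d_1\le(\log N)^2$, both sides are $o(\se)$. Otherwise $|X_i^{(k)}|=(1+o(1))\sqrt{d_k}$ in probability for $k=1,2$, uniformly in $i$. Moreover,
\[
\P\Big(\prod_{k\ge3}|X^{(k)}|^2\ge x^{p-2}\Big)=e^{-(1+o(1))(p-2)x/2}\qquad\text{as }x\to\infty .
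\]
The upper bound follows from the arithmetic--geometric mean inequality and the $\chi^2$ tail. The lower bound follows by requiring $|X^{(k)}|^2\ge x$ for every $k\ge3$. Hence $\max_i\|T_i\|/t\to1$ in probability, and in $L_1$ by \eqref{eq:A}.

By \eqref{eq:Theta}, it remains to show that $\Theta(t)/\mathsf b\to1$. The entries of $W$ are i.i.d.\ $\mathcal N(0,N)$. Inserting fixed unit vectors $v_3,\dots,v_p$ into $W+t\,e_1\otimes\cdots\otimes e_1$ gives a matrix distributed as $\sqrt NY+t'e_1\otimes e_1$. Here $Y$ is a standard Gaussian $d_1\times d_2$ matrix and $|t'|\le t$, with equality when all $v_k=e_1$. The norm of this matrix has standard deviation at most $\sqrt N$, and its mean is nondecreasing in $|t'|$. Since $d_3,\dots,d_p$ are fixed, nets of fixed cardinality give
\[
\Theta(t)=(1+o(1))\,\E\|\sqrt NY+t\,e_1\otimes e_1\| .
\]
By \cite{BGN12}, the last expectation is asymptotic to $\sqrt N(\sqrt{d_1}+\sqrt{d_2})$ if $t^2\le N\sqrt{d_1d_2}$, and to $\sqrt{(t^2+Nd_1)(t^2+Nd_2)}/t$ otherwise. To apply that result, pass to subsequences along which $t^2/(Nd_1)$ converges; the limits $0$ and $\infty$ follow from the triangle inequality. Substituting $t^2=\omega d_1d_2$ gives $\mathsf b$.
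\end{proof}

\section{Multi-product empirical processes}\label{sec:process}

We prove Theorem~\ref{thm:process} by Lindeberg's method for a smoothed maximum, following \cite{Cha,CCK}. Two features matter here. The functions are truncated from above only, so one truncated process serves for both the upper and the lower bound. All estimates are uniform in a deterministic drift, so any fixed set of observations can be exempted from the Gaussian replacement.

\subsection{Background and auxiliary results}

For $\beta>0$ and $x\in\R^\F$, let $F(x):=\beta^{-1}\log\sum_{f}e^{\beta x(f)}$. Then
\begin{equation}\label{eq:soft}
\max_fx(f)\le F(x)\le\max_fx(f)+D/\beta .
\end{equation}
Given $z,y\in\R^\F$, write $\langle\cdot\rangle_\theta$ for the average over $\F$ with weights proportional to $e^{\beta z(f)+\theta y(f)}$, and put $\mathsf k(\theta):=\log\langle e^{\theta y}\rangle_0$. Then
\begin{equation}\label{eq:cumulant}
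F(z+y)-F(z)=\mathsf k(\beta)/\beta,\qquad\mathsf k'(\theta)=\langle y\rangle_\theta,\qquad|\mathsf k'''(\theta)|\le8\langle|y|^3\rangle_\theta .
\end{equation}

\begin{lemma}\label{lem:tilt}
Let $a>0$. If $y\le a$ coordinatewise and $0\le\theta\le1/a$, then $\langle|y|^j\rangle_\theta\le9\langle|y|^j\rangle_0$ for all $j\ge1$.
\end{lemma}

\begin{proof}
The function $y_-^j$ is nonincreasing in $y$ and $e^{\theta y}$ is nondecreasing. Chebyshev's association inequality gives $\langle y_-^j\rangle_\theta\le\langle y_-^j\rangle_0$. If $\theta\langle y\rangle_0\ge-1$, then $e^{\theta y}/\langle e^{\theta y}\rangle_0\le e^2$ by Jensen's inequality, so $\langle y_+^j\rangle_\theta\le e^2\langle y_+^j\rangle_0$. Otherwise $\langle|y|\rangle_0>1/\theta\ge a$, so $\langle y_+^j\rangle_\theta\le a^j\le\langle|y|^j\rangle_0$.
\end{proof}

\begin{lemma}\label{lem:lind}
Let $a\ge1$, $0<\beta\le1/a$ and $0\le n\le N$. Let $\eta,\eta_1,\dots,\eta_n$ be i.i.d.\ centered vectors in $\R^\F$ with $\eta(f)\le a$ and $\|\eta(f)\|_{L_q}\lesssim q^{p/2}$ for all $f\in\F$ and $q\ge1$. Let $G$ be a centered Gaussian vector in $\R^\F$ with variances $O(1)$, whose covariance differs entrywise from that of $\eta$ by at most $\varsigma$. For every $x\in\R^\F$, the variable $Y=F(x+\sum_{i\le n}\eta_i)$ satisfies:
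\begin{enumerate}
\item[(i)] $|\E Y-\E F(x+\sqrt NG)|\lesssim N\beta^2+N\varsigma+(N-n)$;
\item[(ii)] $\P\big(Y-\E Y>C(\sqrt{Nt}+at)\big)\le e^{-t}$ for $t\ge0$;
\item[(iii)] $\|Y-\E Y\|_{L_q}\lesssim\sqrt N\,q^{(p+1)/2}$ for $q\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z$. For $y=\eta$, Taylor's formula, \eqref{eq:cumulant} and Lemma~\ref{lem:tilt} give
\[
\E F(z+y)-F(z)=\frac\beta2\,\E\big(\langle y^2\rangle_0-\langle y\rangle_0^2\big)+O(\beta^2).
\]
The same expansion holds for $y=G$. Indeed, for $0\le\theta\le1$, Jensen's inequality and the Cauchy--Schwarz inequality give
\[
\E\langle|G|^3\rangle_\theta\le\big\langle\E\,|G|^3e^{\theta(G-\langle G\rangle_0)}\big\rangle_0\lesssim1 .
\]
The two quadratic terms differ by at most $\beta\varsigma$. Replacing one $\eta_i$ by an independent copy of $G$ thus costs $O(\beta^2+\varsigma)$. Adding each of the remaining $N-n$ copies of $G$ costs $O(1)$. This proves (i).

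Let $z_i=x+\sum_{j\ne i}\eta_j$ and $\delta_i=F(z_i+\eta_i)-F(z_i)$, and let $\E_i$ denote expectation over $\eta_i$ alone. We have $\delta_i\le a$, and $\E_i\delta_i\ge0$ by convexity of $F$. By \eqref{eq:cumulant} and Lemma~\ref{lem:tilt}, $|\delta_i|\le9\langle|\eta_i|\rangle_0$, where the weights depend only on $z_i$. Hence $(\E_i|\delta_i|^q)^{1/q}\lesssim q^{p/2}$.

The martingale differences of $Y$ are $d_i=\E[\delta_i-\E_i\delta_i\mid\eta_1,\dots,\eta_i]$. They are bounded above by $a$, and their conditional $L_q$-norms are $O(q^{p/2})$. Statement (ii) is now Freedman's inequality \cite{Fre}, which needs only an upper bound on the differences and a bound on their conditional variances. Statement (iii) follows from the martingale inequality $\|\sum_id_i\|_{L_q}^2\le(q-1)\sum_i\|d_i\|_{L_q}^2$ \cite{Rio}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:process}}

By homogeneity, assume that $d_{\psi_2}(\F^{(k)})=1$ for all $k$. A union bound gives $\P(|f(X)|>t)\le2p\exp(-t^{2/p})$ for $f\in\F$, and so $\|f(X)\|_{L_q}\lesssim q^{p/2}$.

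\emph{Truncation.} Let $B=C_0b$. If $C_0=C_0(p)\ge1$ is large enough, then for every $f\in\F$ we have $\E|f(X)|\le B$ and
\[
\max\big\{\P(f(X)>B),\ \|(f(X)-B)_+\|_{L_2}\big\}\le\varpi:=e^{-D/(m+1)}\,\frac{m+1}{eN} .
\]
Define
\[
\eta_i(f):=\min\{f(X_i),B\}-\E\min\{f(X),B\},\qquad\beta:=\min\big\{(D/N)^{1/3},\,1/(2B)\big\}.
\]
Then $\eta_i\le2B$, and
\begin{equation}\label{eq:trunc}
\eta_i(f)-\varpi\le f(X_i)-\E f(X)\le\eta_i(f)+(f(X_i)-B)_+ .
\end{equation}
The covariances of $\eta_i$ and of $G=W/\sqrt N$ differ entrywise by $O(\varpi)$. Each of $D/\beta$, $N\beta^2$, $N\varpi$ and $m+1$ is $O(\Delta)$.

For $|I|\le m$, put
\[
x_I(f):=\sum_{i\in I}f(X_i),\qquad Y_I:=F\Big(x_I+\sum_{i\notin I}\eta_i\Big),\qquad Y_I':=\max_f\big(x_I(f)+W(f)\big).
\]
Thus $M_j=\max_{|I|\le j}Y_I'$. Let $\bar Y_I$ and $\bar Y_I'$ be the conditional means of $Y_I$ and $Y_I'$ given $(X_i)_{i\in I}$. We apply Lemma~\ref{lem:lind} under this conditioning, with $x=x_I$ and $n=N-|I|$. Part (i) and \eqref{eq:soft} give, almost surely,
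\begin{equation}\label{eq:means}
|\bar Y_I-\bar Y_I'|\lesssim\Delta\qquad\text{for all }|I|\le m .
\end{equation}

\emph{Upper bound.} Let $J(f):=\{i:f(X_i)>B\}$ and
\[
\mathcal R:=\sum_{f\in\F}\mathbf 1_{\{|J(f)|>m\}}\sum_{i=1}^N(f(X_i)-B)_+ .
\]
The term indexed by $(f,i)$ vanishes unless $m$ indices other than $i$ belong to $J(f)$. By independence,
\[
\E\mathcal R\le e^DN\binom{N-1}m\varpi^{m+1}=(m+1)\,e^D\binom N{m+1}\varpi^{m+1}\le m+1 .
\]
Given $f$, take $I=J(f)$ if $|J(f)|\le m$, and $I=\emptyset$ otherwise. Using the upper bound in \eqref{eq:trunc} for $i\notin I$, we find
\[
Z\le\max_{|I|\le m}Y_I+Cm+\mathcal R .
\]
For $m\ge1$, Lemma~\ref{lem:lind}(ii) and a union bound over at most $e^{2h(m)}$ sets give
\[
\E\max_{|I|\le m}(Y_I-\bar Y_I)\lesssim\sqrt{Nh(m)}+Bh(m)\lesssim\Delta .
\]
For $m=0$ this expectation is zero. Since $W$ is independent of the sample, Jensen's inequality gives $\E\max_{|I|\le m}\bar Y_I'\le\E M_m$. Together with \eqref{eq:means}, this proves $\E Z\le\E M_m+C\Delta$.

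\emph{Lower bounds.} By \eqref{eq:soft} and the lower bound in \eqref{eq:trunc}, we have $Z\ge Y_I-C\Delta$ for every $|I|\le m$. Taking $I=\emptyset$ and using \eqref{eq:means} gives $\E Z\ge\E M_0-C\Delta$. More generally,
\[
M_K-Z\le C\Delta+\max_{|I|\le K}\big(|Y_I-\bar Y_I|+|Y_I'-\bar Y_I'|\big).
\]
By Lemma~\ref{lem:lind}(iii) and Gaussian concentration, each term in this maximum has $L_q$-norm $O(\sqrt Nq^{(p+1)/2})$. There are at most $(N+1)^K$ terms. Choosing $q=2+K\log(N+1)$ bounds the mean of the maximum by $C\sqrt N(1+K\log N)^{(p+1)/2}$, as required.\qed

\appendix
\section{Proofs of auxiliary results}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
By duality, $A_k(m)\le2\max_{I,a}|\sum_{i\in I}a_iX_i^{(k)}|$, where $|I|\le m$ and $a$ ranges over a $1/2$-net of the unit sphere of $\R^I$. There are $e^{O(h(m))}$ such sums. Each is centered, has covariance $\Sigma^{(k)}$, and satisfies \eqref{eq:subg} with constant $O(\kappa)$. By \cite{HKZ}, the norm of such a vector exceeds $C(\tau_k+\sigma_k\sqrt t)$ with probability at most $e^{-t}$. A union bound proves \eqref{eq:A}.

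In terms of $\sigma_k$ and $\tau_k$, the bound \eqref{eq:CS} reads
\[
\E\|S\|\lesssim\sqrt N\sum_k\tau_k\prod_{l\ne k}\sigma_l+\prod_k\big(\tau_k+\sigma_k\sqrt{\log N}\big).
\]
Divide by $\sqrt N$ and let $N\to\infty$ with the law of $X$ fixed. The law of $W/\sqrt N$ does not depend on $N$, so the central limit theorem and Fatou's lemma bound $\E\|W\|$ as in \eqref{eq:W}. The first two moments of a Gaussian norm are comparable, which gives \eqref{eq:W}. Finally, \eqref{eq:Q} follows from these bounds, \eqref{eq:sparse}, \eqref{eq:A} and H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:lower}
If $(X^{(1)},\dots,X^{(p)})$ is jointly Gaussian and $N\ge N_0(p)$, then $\E V_1\gtrsim\se$.
\end{lemma}

\begin{proof}
Normalize so that $\|\Sigma^{(k)}\|=1$. Since $V_1\ge\max\{\|W\|,\frac12\max_i\|T_i\|\}$, it suffices to show that $\E\|W\|\gtrsim\sg$ and $\E\max_i\|T_i\|\gtrsim\sj$. Let $v_k$ be a leading unit eigenvector of $\Sigma^{(k)}$, and put $Y_k=\langle X^{(k)},v_k\rangle\sim\mathcal N(0,1)$.

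The variance of a product of $p$ jointly Gaussian standard variables is a continuous function of their correlation matrix. It never vanishes, because a product of nonzero linear forms is not constant. By compactness it is bounded below in terms of $p$. For an orthonormal basis $(e_j)$ of $H^{(1)}$, we get
\[
\E\|W\|^2\ge\E|W(\cdot,v_2,\dots,v_p)|^2=N\sum_j\mathrm{Var}\big(\langle X^{(1)},e_j\rangle Y_2\cdots Y_p\big)\gtrsim Nr_1 .
\]
Comparability of Gaussian moments gives $\E\|W\|\gtrsim\sg$.

Next, write $Y_k=\langle g,a_k\rangle$, where $g$ is standard Gaussian in dimension at most $p$ and the $a_k$ are unit vectors. A random choice shows that some unit vector $a$ has $|\langle a,a_k\rangle|\gtrsim1$ for every $k$. For large $N$, the event $|g-\sqrt{\log N}\,a|\le1$ has probability at least $N^{-2/3}$, and on it $|Y_k|\gtrsim\sqrt{\log N}$ for every $k$. So, with probability $1-o(1)$, some index $i$ has $|X_i^{(k)}|\gtrsim\sqrt{\log N}$ for all $k$. If $r_k\ge C\log N$ with $C$ large, Gaussian concentration also gives $\min_i|X_i^{(k)}|\ge\sqrt{r_k}/2$ with probability at least $1-1/N$. On the intersection of these events, $\max_i\|T_i\|\gtrsim\sj$.
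\end{proof}

\end{document}
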